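\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MI}{\mathcal{I}}
\newcommand{\Fr}{\mathrm{F}}
\newcommand{\op}{\mathrm{op}}

\title{Optimal rates for testing quantum states\\ with measurements on $t$ copies at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider hypothesis tests for an unknown $d$-dimensional quantum state in which at most $t$ copies may be measured jointly, and each measurement may be chosen in the light of earlier outcomes. We show that the number of copies needed to detect a separation $\epsilon$ in trace norm is, up to constant factors,
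\[
\max\biggl\{\frac{d}{\epsilon^2},\ \min\biggl(\frac{d^{3/2}}{t^{1/4}\epsilon^2},\ \frac{d^2}{t\epsilon^4}\biggr)\biggr\},
\]
for all $d$ and $t$ and all $\epsilon$ below a constant. This holds for mixedness testing, state certification and two-sample testing, and, when $t\geq 2$, for independence testing. In particular, the sample size of unrestricted tests is attainable if and only if $t$ is at least of order $\min(d^2,d/\epsilon^2)$. The upper bounds come from permutation tests based on an unbiased bilinear estimator of a squared distance, and the lower bound from an entropy argument that covers all adaptive procedures.
\end{abstract}

\section{Introduction}

Among the first questions one asks of a quantum device are whether it prepares the intended state, whether it prepares the same state as another device, and whether two parts of its output are independent. These are the quantum forms of goodness-of-fit, two-sample and independence testing. They have one feature with no classical counterpart: the statistician must decide how to measure the data, and can do better by measuring many copies of the state together. Since such a measurement requires the copies to be stored and manipulated coherently, the number of copies that can be measured at once is a resource, just as the sample size is.

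The two extreme cases are well understood. Write $d$ for the dimension and $\epsilon$ for the separation in trace norm. With unrestricted measurements, the minimax sample size is of order $d/\epsilon^2$. This was proved by \citet{OW15} for testing whether a state is maximally mixed, by \citet{BOW19} for general null states and for two samples, and by \citet{Yu21} for independence. When the copies are measured one at a time, the sample size for mixedness testing rises to $d^{3/2}/\epsilon^2$. This is due to \citet{BCL20} for non-adaptive measurements and to \citet{CHLL22} for adaptive ones. For further restrictions on single-copy measurements, see \citet{LA24} and \citet{ADLY26}, and for separation in fidelity, see \citet{SST26}.

Much less is known when up to $t$ copies can be measured at once. \citet{CCHL21} gave lower bounds for mixedness testing in this model, and \citet{CLL24} studied the corresponding question for estimating the whole state at high precision. The closest work to ours is that of \citet{WC26}. Their tests use measurements that are fixed in advance, and nearly attain the unrestricted rate for certification once $t=d^2$. Their lower bounds show that, at high precision, $t$ must be at least a positive power of $d$ for this to be possible. This leaves polynomial gaps both in the optimal sample size and in the value of $t$ at which the restriction ceases to matter.

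We borrow our calibration from the classical independence test of \citet{BKS21}. They expand a squared $L^2$-distance in an orthonormal basis, estimate it without bias by a $U$-statistic, and calibrate by permutations, so that the power can be read off from two moments under the alternative. They obtain matching lower bounds by perturbing the basis coefficients independently at random. For quantum states the analogous statistic is an operator, and the new question is how it should be measured when its two arguments cannot all be held in memory together.

In this paper, we determine the minimax sample size for every $t$, up to constant factors (Theorem~\ref{Thm:Main}). It turns out that there are two ways of measuring the statistic, and that one or the other is always optimal. The first evaluates it separately within each batch of copies. The second estimates one argument of the bilinear form, and then treats this estimate as an observable to be measured on fresh copies. The second method improves on single-copy tests by a factor of $t^{1/4}$. To our knowledge, neither this upper bound nor a matching lower bound at intermediate values of $t$ was previously available.

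The model and the main result are presented in Section~\ref{Sec:SetUp}, the tests in Section~\ref{Sec:Upper} and the lower bound in Section~\ref{Sec:Lower}. Section~\ref{Sec:Discussion} lists some questions that remain, and all proofs are in Section~\ref{Sec:Proofs}.

Several further ideas are borrowed. Converting a quadratic functional into a linear one by a round of interaction is due, in the setting of local privacy, to \citet{BB20} and \citet{BRS23}. The estimator in Lemma~\ref{Lemma:Estimator} is a Gaussian variant of one introduced by \citet{PSTW25}. The plan of the lower bound, which controls the divergence of each round by the information gathered in earlier rounds, comes from the classical work of \citet{ACLST22}. Our main addition to that plan is Lemma~\ref{Lemma:NextBatch}, which deals with an entire batch by regarding the copies already in memory as quantum side information. It requires no expansion in powers of $\epsilon$, and this is why our result is not confined to high precision.

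\medskip
\noindent\emph{Notation:} Let $[n]:=\{1,\ldots,n\}$. We write $\mathcal{H}_d$ for the real space of $d\times d$ Hermitian matrices, with inner product $\tr(XY)$, and $\|\cdot\|_1$, $\|\cdot\|_\Fr$ and $\|\cdot\|_\op$ for the trace, Frobenius and operator norms. The positive semidefinite order is $\preceq$, and $X_+$ is the positive part of $X$. For $X\succeq0$ and $Y\succ0$, let $D(X\|Y):=\tr\{X(\log X-\log Y)\}$. The same symbol denotes Kullback--Leibler divergence, and $\MI(\cdot\,;\cdot)$ denotes mutual information. We use the chain rule, convexity and data processing for these quantities without further comment \citep[e.g.][]{Wilde17}. The constants implicit in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on the error probabilities $\alpha$ and $\beta$. Finally, the unit sphere of $\C^d$ has a subset $\mathcal{N}$ with
\begin{equation}\label{Eq:Net}
|\mathcal{N}|\leq 81^d\quad\text{and}\quad \|X\|_\op\leq 2\max_{w\in\mathcal{N}}|w^*Xw|\quad\text{for all }X\in\mathcal{H}_d;
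\end{equation}
one may take a $1/4$-net \citep[e.g.][Chapter~4]{Vershynin18}.

\section{Problem set-up and preliminaries}\label{Sec:SetUp}

A \emph{state} on $\C^d$ is a matrix $\rho\succeq0$ with $\tr\rho=1$. A \emph{measurement} on $s$ copies is a family $(\Lambda_x)$ of positive semidefinite operators on $(\C^d)^{\otimes s}$ that sum to the identity; its outcome is $x$ with probability $\tr(\Lambda_x\rho^{\otimes s})$. General outcome spaces are allowed, in which case $\Lambda_x$ is a density and sums over $x$ are integrals. To measure a Hermitian operator $O$ is to measure its spectral projections and report the eigenvalue. In the state $\rho$, the result has mean $\tr(\rho O)$ and second moment $\tr(\rho O^2)$.

An \emph{$(n,t)$-test} proceeds in rounds. In each round it measures at most $t$ unused copies, records the outcome and discards those copies. The number of copies and the measurement may depend on all earlier outcomes and on an independent random seed. After using at most $n$ copies in total, the test accepts or rejects. We consider four problems, each of the form
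\[
H_0:\rho=\sigma\qquad\text{against}\qquad H_1:\|\rho-\sigma\|_1\geq\epsilon,
\]
where $\rho$ is an unknown state on $\C^d$.
\begin{description}
\item[(M)] \emph{Mixedness:} $\sigma=I/d$.
\item[(C)] \emph{Certification:} $\sigma$ is known, and we take the worst case over $\sigma$.
\item[(T)] \emph{Two samples:} $\sigma$ is unknown, and copies of both states count towards $n$ and $t$.
\item[(I)] \emph{Independence:} $\C^d=\C^{d_1}\otimes\C^{d_2}$ with $d_1,d_2\geq2$, and $\sigma=\rho_1\otimes\rho_2$ is the product of the two marginals (partial traces) of $\rho$.
\end{description}
In each problem, let $n^*$ be the least $n$ for which some $(n,t)$-test has Type I error at most $\alpha$ throughout $H_0$ and Type II error at most $\beta$ throughout $H_1$. Define
\[
R(d,t,\epsilon):=\max\biggl\{\frac{d}{\epsilon^2},\ \min\biggl(\frac{d^{3/2}}{t^{1/4}\epsilon^2},\ \frac{d^2}{t\epsilon^4}\biggr)\biggr\}.
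\]

\begin{thm}\label{Thm:Main}
Let $\alpha,\beta\in(0,1)$ satisfy $\alpha+\beta<1$. There exist $c,C,\epsilon_0>0$, depending only on $\alpha$ and $\beta$, such that for all $d\geq2$, $t\in\mathbb{N}$ and $\epsilon\in(0,\epsilon_0]$,
\[
c\,R(d,t,\epsilon)\leq n^*\leq C\,R(d,t,\epsilon)
\]
in each of the problems \textup{(M)}, \textup{(C)} and \textup{(T)}. The same holds in problem \textup{(I)}, where for the upper bound we assume that $t\geq2$.
\end{thm}

The shape of this trade-off depends on the precision. When $\epsilon\leq d^{-1/2}$, the sample size decreases like $t^{-1/4}$ until $t=d^2$, and is constant thereafter. When $\epsilon>d^{-1/2}$, there is an elbow:
\[
R(d,t,\epsilon)=\begin{cases}
d^{3/2}t^{-1/4}\epsilon^{-2}&\text{if }t\leq d^{2/3}\epsilon^{-8/3},\\
d^2t^{-1}\epsilon^{-4}&\text{if }d^{2/3}\epsilon^{-8/3}\leq t\leq d\epsilon^{-2},\\
d\epsilon^{-2}&\text{if }t\geq d\epsilon^{-2}.
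\end{cases}
\]
Solving for $t$ gives the following immediate consequence.

\begin{cor}\label{Cor:Threshold}
In the setting of Theorem~\ref{Thm:Main}, if $t\geq\min(d^2,d/\epsilon^2)$, then $n^*\leq Cd/\epsilon^2$. Conversely, if $n^*\leq Kd/\epsilon^2$ for some $K\geq c$, then $t\geq(c/K)^4\min(d^2,d/\epsilon^2)$.
\end{cor}

Thus the value $t=d^2$ of \citet{WC26} cannot be improved, beyond a constant factor, when $\epsilon\leq d^{-1/2}$. For larger $\epsilon$, an optimal test must be able to measure a constant fraction of all its copies at once.

We will need three classical facts about tensor powers. For a permutation $\pi$ of $[s]$ with $\mathrm{cyc}(\pi)$ cycles, let $W_\pi$ be the operator that permutes the factors of $(\C^d)^{\otimes s}$. For a partition $\lambda$ of $s$, let $\ell(\lambda)$ be its number of rows and $\lambda'$ its conjugate. We write $(i,j)\in\lambda$ if $1\leq j\leq\lambda_i$.
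\begin{description}
\item[(S1)] There are mutually orthogonal projections $\Pi_\lambda$, indexed by the partitions of $s$ with $\ell(\lambda)\leq d$, that sum to the identity and commute with every $W_\pi$ and every $X^{\otimes s}$. Let $H\in\mathcal{H}_d$ have eigenvalues $h_1,\ldots,h_d$, and let $H^{(i)}$ denote $H$ acting on the $i$th factor. On the range of $\Pi_\lambda$, each eigenvalue of $\sum_iH^{(i)}$ has the form $\sum_j\mu_jh_j$, where $\mu$ is majorised by $\lambda$. This is Schur--Weyl duality \citep[e.g.][]{GW09}.
\item[(S2)] On the range of $\Pi_\lambda$, the operator $\sum_\pi k^{\mathrm{cyc}(\pi)}W_\pi$ acts as the scalar $\prod_{(i,j)\in\lambda}(k+j-i)$, for every $k$ \citep{Jucys74}. Comparing coefficients of $k^{s-1}$, the sum of all transpositions acts as $\sum_{(i,j)\in\lambda}(j-i)=(\|\lambda\|_2^2-\|\lambda'\|_2^2)/2$.
\item[(S3)] If $\lambda$ is drawn with probability $\tr(\Pi_\lambda\rho^{\otimes s})$, then $\ell(\lambda)$ is distributed as the length of the longest strictly decreasing subsequence of $s$ independent letters, whose common distribution is the spectrum of $\rho$ \citep{Schensted61,OW15}.
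\end{description}
The powers of $t$ in our upper and lower bounds have a common source in the following standard consequence of \textbf{(S3)}.

\begin{lemma}\label{Lemma:Height}
Let $\lambda$ be as in \textbf{\textup{(S3)}}, for any state $\rho$. Then $\E e^{u\ell(\lambda)}\leq e^{6us^{1/2}}$ for $u\in[0,1/2]$, and $\E\ell(\lambda)\leq\min(d,6s^{1/2})$.
\end{lemma}

\section{Upper bounds}\label{Sec:Upper}

It is enough to construct tests for problem (T). In (M) and (C) the statistician can prepare copies of $\sigma$. In (I), the first part of one copy of $\rho$ together with the second part of another is a copy of $\rho_1\otimes\rho_2$, so, as in \citet{BKS21}, the marginals need not be estimated. Throughout this section, $\Delta:=\rho-\sigma$ and $\omega:=\rho+\sigma$.

Both of our tests end by producing real random variables $Z_1,\ldots,Z_m$, each of which changes sign when certain copies of $\rho$ are exchanged with copies of $\sigma$. We calibrate by making these exchanges at random. Let $B:=\lceil4/(\alpha\beta)\rceil$, and let $(e_{bi})_{b\in[B],i\in[m]}$ be independent uniform signs, independent of the data. Put $T:=\sum_iZ_i$ and $T^{(b)}:=\sum_ie_{bi}Z_i$, and reject $H_0$ when
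\begin{equation}\label{Eq:pvalue}
P:=\frac{1+|\{b\in[B]:T^{(b)}\geq T\}|}{1+B}\leq\alpha.
\end{equation}
The power statement below follows the Markov--Chebyshev argument of \citet[Theorem~2]{BKS21}.

\begin{lemma}\label{Lemma:Perm}
Let $Z_1,\ldots,Z_m$ be independent and identically distributed.
\begin{enumerate}
\item[(i)] If $Z_1$ is symmetric about zero, then $\Pb(P\leq\alpha)\leq\alpha$.
\item[(ii)] If $Z_1$ has mean $\mu>0$ and variance $v$, and $m\geq4(1+2v/\mu^2)/(\alpha\beta)$, then $\Pb(P>\alpha)\leq\beta/2$.
\end{enumerate}
\end{lemma}

The level of our tests is therefore guaranteed at every sample size, and all moment calculations can be confined to the alternative.

\subsection{Measuring the statistic within a batch}\label{Sec:Within}

Call a copy of $\rho$ together with a copy of $\sigma$ a \emph{unit}. For $X\in\mathcal{H}_d$, the operator $\phi(X):=X\otimes I-I\otimes X$ on a unit has mean $\tr(X\Delta)$. Given an orthonormal basis $(E_a)$ of $\mathcal{H}_d$, the kernel
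\[
h:=\sum_a\phi(E_a)\otimes\phi(E_a)
\]
acts on two units and has mean $\|\Delta\|_\Fr^2$. On $2r$ units, we form the $U$-statistic
\begin{equation}\label{Eq:Ustat}
\hat D_r:=\frac1{r^2}\sum_{i=1}^r\sum_{j=r+1}^{2r}h_{ij},
\end{equation}
where $h_{ij}$ is $h$ acting on units $i$ and $j$. This is a decoupled form of the estimator of \citet{BOW19}. Our first test measures $\hat D_r$ on each of $m$ batches, and applies~\eqref{Eq:pvalue} to the outcomes. Its analysis is routine.

\begin{prop}\label{Prop:Within}
Let $t\geq4$ and $\epsilon\in(0,1]$. For suitable $r\leq t/4$ and $m$, this test solves problem \textup{(T)} using $n\lesssim d/\epsilon^2+d^2/(t\epsilon^4)$ copies.
\end{prop}

\subsection{Measuring the statistic across batches}\label{Sec:Across}

The statistic~\eqref{Eq:Ustat} ignores every pair of units that lie in different batches, and these are the great majority when $t$ is small. To use such pairs, we must convert one argument of the kernel into classical data.

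Let $\nu_k$ be the distribution of a $d\times k$ matrix with independent standard complex Gaussian entries, and let $c_\lambda:=\prod_{(i,j)\in\lambda}\{\ell(\lambda)+j-i\}>0$. On $s$ copies, consider the measurement with outcome $(\lambda,G)$ that is given by
\begin{equation}\label{Eq:POVM}
c_\lambda^{-1}\,\Pi_\lambda\,(GG^*)^{\otimes s}\,\nu_{\ell(\lambda)}(dG),\qquad\text{and set}\qquad\hat\rho:=\frac{GG^*-\ell(\lambda)I}{s}.
\end{equation}
The variance bound below is, up to a constant, that of \citet{PSTW25}. The Gaussian form allows us to compute the entire moment generating function.

\begin{lemma}\label{Lemma:Estimator}
The operators in~\eqref{Eq:POVM} form a measurement. For every state $\rho$ and every $H\in\mathcal{H}_d$ with $\|H\|_\Fr\leq1/2$,
\[
\log\E\exp\bigl[s\tr\{H(\hat\rho-\rho)\}\bigr]\leq2s\tr\{(\rho+3s^{-1/2}I)H^2\}.
\]
Consequently $\E\hat\rho=\rho$, and $\Var\tr(H\hat\rho)\leq4s^{-1}\tr\{(\rho+3s^{-1/2}I)H^2\}$ for all $H\in\mathcal{H}_d$.
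\end{lemma}

Fix $s\leq\min(t,d^2)$, let $\tau:=6s^{-1/2}$, and let $n_1$ be a multiple of $s$. Our second test has three stages, each of which uses $n_1$ fresh copies of $\rho$ and $n_1$ fresh copies of $\sigma$.
\begin{enumerate}
\item Apply~\eqref{Eq:POVM} to batches of size $s$. Let $\hat\omega$ be the average estimate of $\rho$ plus the average estimate of $\sigma$, and set
\[
\Omega:=(\hat\omega-\tau I/2)_++I/d.
\]
Let $\mathcal{L}$ be the inverse of the map $X\mapsto(\Omega X+X\Omega)/2$ on $\mathcal{H}_d$.
\item Apply~\eqref{Eq:POVM} in the same way. Let $\hat\Delta$ be the average estimate of $\rho$ minus the average estimate of $\sigma$, and set $O:=\mathcal{L}(\hat\Delta)$.
\item For $i\in[n_1]$, measure $O$ on one copy of $\rho$ and on one copy of $\sigma$, and let $Z_i$ be the first outcome minus the second. Apply~\eqref{Eq:pvalue} with $m=n_1$.
\end{enumerate}
Given $\Omega$, the average of the $Z_i$ is an unbiased estimator of the weighted squared distance $\tr\{\Delta\mathcal{L}(\Delta)\}$.

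\begin{thm}\label{Thm:Across}
The three-stage test is a $(6n_1,t)$-test for problem \textup{(T)}, and its Type I error is at most $\alpha$. There exists $C_1=C_1(\alpha,\beta)>0$ such that, for $\epsilon\in(0,1]$, its Type II error is at most $\beta$ whenever
\begin{equation}\label{Eq:n1}
n_1\geq C_1\biggl(ds^{1/2}+\frac{d^{3/2}}{s^{1/4}\epsilon^2}\biggr).
\end{equation}
\end{thm}

To see where the second term comes from, suppose that both states are close to $I/d$, and ignore the weights. The signal $\|\Delta\|_\Fr^2$ is at least $\epsilon^2/d$. Each of the $d^2$ coordinates of $\hat\Delta$ has variance of order $1/(n_1s^{1/2})$, so the inner product of two independent estimates has variance of order $d^2/(n_1^2s)$. This leads to a sample size of $d^2/(s^{1/2}\epsilon^2)$. However, once $\hat\Delta$ is known, only one coordinate of the second argument is needed, and this coordinate can be measured directly with variance $1/(n_1d)$. The variance of the statistic then falls to $d/(n_1^2s^{1/2})$, which gives the second term in~\eqref{Eq:n1}.

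For general states, directions of large eigenvalue are noisier, and the first stage serves to downweight them. It is a batched version of the relative-error tomography of \citet{PSTW26}, and the weights are of the Bures type used by \citet{BOW19}. Its cost, $ds^{1/2}$, exceeds the second term in~\eqref{Eq:n1} exactly when $s$ lies beyond the elbow $d^{2/3}\epsilon^{-8/3}$, where Proposition~\ref{Prop:Within} takes over.

\section{Lower bounds}\label{Sec:Lower}

We compare $I/d$ with a random perturbation of it. Let $\mathcal{V}\subseteq\mathcal{H}_d$ be a space of traceless matrices of dimension $M\geq d^2/2$, and let $F_1,\ldots,F_M$ be a basis of $\mathcal{V}$ with $\tr(F_aF_b)=d\,1_{\{a=b\}}$. Let $\xi_1,\ldots,\xi_M$ be independent and uniform on $[-1,1]$. For $\kappa\geq1$ and $\eta\in(0,1/2]$, define
\begin{equation}\label{Eq:Prior}
U:=\frac1{\kappa M^{1/2}}\sum_{a=1}^M\xi_aF_a,\qquad\rho_\xi:=\frac{I+\eta V}{d},
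\end{equation}
where $V$ is the point of the convex set $\{X\in\mathcal{V}:\|X\|_\op\leq1\}$ nearest to $U$ in Frobenius norm. This follows the random-sign construction of \citet{BKS21}; a quantum version of that type of prior appears in \citet{LA24}. We use continuous coefficients, and project instead of conditioning, so that the $\xi_a$ remain independent and $\xi\mapsto\rho_\xi$ is Lipschitz.

The argument has two parts. The first limits how quickly a test can learn about $\xi$. Given a measurement $(\Lambda_x)$ on $s$ copies, let $\Gamma_x$ be the gradient of $\rho\mapsto\log\tr(\Lambda_x\rho^{\otimes s})$ within the space of traceless Hermitian matrices.

\begin{lemma}\label{Lemma:Fisher}
Let $\rho\succ0$ be a state, and let $X$ be the outcome of any measurement on $\rho^{\otimes s}$. Then $\E\Gamma_X=0$ and
\[
\E\|\Gamma_X\|_\Fr^2\leq\|\rho^{-1}\|_\op^2\,s\min(d,6s^{1/2}).
\]
\end{lemma}

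For $s=1$ this is a form of the inequality of \citet{GM00}, and the main step for general $s$ is taken from \citet{CLL24}; we make no claim of novelty for it. The second part shows that a test that knows little about $\xi$ can extract little evidence from its next batch, whichever measurement it chooses.

\begin{lemma}\label{Lemma:NextBatch}
Let $X$ be any random element defined jointly with $\xi$. Then
\[
\E\,D\bigl(\E(\rho_\xi^{\otimes s}\mid X)\,\big\|\,(I/d)^{\otimes s}\bigr)\leq\frac{8s\eta^2}{M}\bigl\{\MI(\xi;X)+s\eta^2\bigr\}+2s\eta^2\,\Pb(V\neq U).
\]
\end{lemma}

The two terms in braces are the information about $\xi$ held in classical memory and a bound on the information held in quantum memory. Combining the lemmas gives our general lower bound.

\begin{thm}\label{Thm:KL}
Consider any adaptive procedure with $m$ rounds, each of which measures exactly $s$ copies, and let $N:=ms$. Let $\Pb_0$ be the distribution of its seed and outcomes when the state is $I/d$, and let $\Pb_1$ be their marginal distribution when the state is $\rho_\xi$. Then
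\[
D(\Pb_1\|\Pb_0)\leq\frac{256N^2\eta^4}{d^2}\min\biggl(1,\frac{s^{1/2}}{d}\biggr)+\frac{16Ns\eta^4}{d^2}+2N\eta^2\,\Pb(V\neq U).
\]
\end{thm}

The first term corresponds to the test of Section~\ref{Sec:Across}, and the second to that of Section~\ref{Sec:Within}. The last is exponentially small in $d$ when $\kappa$ is a large constant. Taking $s=1$ recovers the lower bound of \citet{CHLL22} for mixedness testing.

\section{Discussion and outlook}\label{Sec:Discussion}

Theorem~\ref{Thm:Main} shows that, up to constants, joint measurements help in only two ways. They allow copies to be compared directly within a batch, and they allow a direction of departure from the null to be learnt more quickly. It also shows that three stages of adaptivity are as good as any number, and that an unknown null state costs no more than a known one in the worst case.

Some questions are left open. We have not determined the sample size for tests that choose all of their measurements in advance from a shared random seed, so we do not know whether the adaptivity in Section~\ref{Sec:Across} is necessary. We have also not optimised the dependence on $\alpha$ and $\beta$, or considered the circuit complexity of~\eqref{Eq:POVM}. Finally, Lemma~\ref{Lemma:NextBatch} makes no assumption about how $X$ was obtained. It can therefore be combined with information bounds for other restricted classes of measurements, although the resulting rates need not be sharp.

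\section{Proofs of main results}\label{Sec:Proofs}

\subsection{Proofs of the preliminary and upper bounds}

\begin{proof}[Proof of Lemma~\ref{Lemma:Height}]
A given sequence of $k$ independent and identically distributed letters is strictly decreasing with probability at most $1/k!$. By \textbf{(S3)}, for integers $k\geq4s^{1/2}$,
\[
\Pb\{\ell(\lambda)\geq k\}\leq\binom sk\frac1{k!}\leq\Bigl(\frac{e^2s}{k^2}\Bigr)^k\leq2^{-k}.
\]
Hence
\[
\E e^{\ell(\lambda)/2}\leq e^{2s^{1/2}}+\sum_{k\geq4}(e^{1/2}/2)^k\leq e^{2s^{1/2}}+3\leq e^{3s^{1/2}}.
\]
Both claims follow from Jensen's inequality and the fact that $\ell(\lambda)\leq d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lemma:Perm}]
In case (i), the variables $T,T^{(1)},\ldots,T^{(B)}$ are independent and identically distributed given $|Z_1|,\ldots,|Z_m|$, so $\Pb(P\leq\alpha)\leq\alpha$. In case (ii), $T-T^{(1)}=\sum_i(1-e_{1i})Z_i$ has mean $m\mu$ and variance $m(\mu^2+2v)$. By the inequalities of Markov and Chebyshev,
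\[
\Pb(P>\alpha)\leq\frac{\E P}{\alpha}\leq\frac1\alpha\biggl\{\frac1{1+B}+\Pb(T^{(1)}\geq T)\biggr\}\leq\frac1\alpha\biggl\{\frac1{1+B}+\frac{1+2v/\mu^2}{m}\biggr\}\leq\frac\beta2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Within}]
Exchanging the two copies within each of the first $r$ units transforms $\hat D_r$ into $-\hat D_r$. Under $H_0$ it leaves the joint state unchanged, so the outcome is symmetric and Lemma~\ref{Lemma:Perm}(i) applies.

Under $H_1$, the outcome has mean $\mu=\|\Delta\|_\Fr^2\geq\epsilon^2/d$. Since $\sum_aE_a\otimes E_a$ is the swap operator, $h$ is a signed sum of four swaps, so $\|h\|_\op\leq4$. We expand the variance of $\hat D_r$ over ordered pairs of summands in~\eqref{Eq:Ustat}. Summands on disjoint units are uncorrelated, and each of the $r^2$ identical pairs contributes at most $16$. There are at most $2r^3$ pairs that share exactly one unit. The partial expectation of $h$ over either of its units is $\phi(\Delta)$, so each such pair contributes
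\[
\tr\{(\rho\otimes\sigma)\phi(\Delta)^2\}-\mu^2\leq\tr(\omega\Delta^2)\leq2\mu.
\]
The variance is therefore at most $4\mu/r+16/r^2$. By Lemma~\ref{Lemma:Perm}(ii), it suffices to take $m\asymp1+d^2/(r^2\epsilon^4)$. With $r:=\min(\lfloor t/4\rfloor,\lceil d/\epsilon^2\rceil)$, the number of copies is
\[
4rm\lesssim r+\frac{d^2}{r\epsilon^4}\lesssim\frac d{\epsilon^2}+\frac{d^2}{t\epsilon^4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lemma:Estimator}]
By Wick's formula, $\int(GG^*)^{\otimes s}\,\nu_k(dG)=\sum_\pi k^{\mathrm{cyc}(\pi)}W_\pi$. It follows from \textbf{(S2)} that
\begin{equation}\label{Eq:Wick}
\Pi_\lambda\int(GG^*)^{\otimes s}\,\nu_{\ell(\lambda)}(dG)=c_\lambda\Pi_\lambda.
\end{equation}
The operators in~\eqref{Eq:POVM} are products of commuting positive semidefinite operators, and by~\eqref{Eq:Wick} their total is the identity. They therefore form a measurement.

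Let $\|H\|_\Fr\leq1/2$ and $L:=(I-H)^{-1/2}$. The measure $e^{\tr(HGG^*)}\nu_k(dG)$ is $\det(I-H)^{-k}$ times the image of $\nu_k$ under $G\mapsto LG$. Since $\Pi_\lambda$ commutes with $L^{\otimes s}$, we deduce from~\eqref{Eq:Wick} that, with $k=\ell(\lambda)$,
\[
c_\lambda^{-1}\int e^{\tr(HGG^*)}\tr\{\Pi_\lambda(GG^*)^{\otimes s}\rho^{\otimes s}\}\,\nu_k(dG)=\det(I-H)^{-k}\tr\{\Pi_\lambda(L\rho L)^{\otimes s}\}.
\]
Put $z:=\tr(L\rho L)$ and $\psi:=-\tr H-\log\det(I-H)$, and note that $\tilde\rho:=L\rho L/z$ is a state. Summing over $\lambda$ gives
\[
\E e^{s\tr(H\hat\rho)}=z^s\sum_\lambda e^{\psi\ell(\lambda)}\tr(\Pi_\lambda\tilde\rho^{\otimes s}).
\]
For $|x|\leq1/2$, we have $0\leq-x-\log(1-x)\leq x^2$ and $(1-x)^{-1}\leq1+x+2x^2$. Thus $0\leq\psi\leq\tr(H^2)\leq1/4$ and $\log z\leq\tr(\rho H)+2\tr(\rho H^2)$. Lemma~\ref{Lemma:Height}, applied to $\tilde\rho$, now yields
\[
\log\E e^{s\tr(H\hat\rho)}\leq s\tr(\rho H)+2s\tr(\rho H^2)+6s^{1/2}\tr(H^2),
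\]
which is the first claim. For the others, replace $H$ by $uH$ and expand both sides to second order about $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Across}]
Given the first two stages, the $Z_i$ are independent and identically distributed, and under $H_0$ they are symmetric. This proves the claim about the Type I error. From now on, assume $H_1$ and~\eqref{Eq:n1}, and let $A:=\omega+\tau I$.

\emph{First stage.} By Lemma~\ref{Lemma:Estimator} and independence across batches,
\[
\log\E\exp\bigl[n_1\tr\{H(\hat\omega-\omega)\}\bigr]\leq2n_1\tr(AH^2)\qquad\text{whenever }\|H\|_\Fr\leq1/2.
\]
For a unit vector $y$, take $H=\pm yy^*/16$. Since $y^*Ay\geq\tau$, Markov's inequality gives
\[
\Pb\bigl\{|y^*(\hat\omega-\omega)y|>y^*Ay/4\bigr\}\leq2e^{-n_1y^*Ay/128}\leq2e^{-n_1\tau/128}.
\]
We apply this with $y$ proportional to $A^{-1/2}w$, for each $w$ in the net~\eqref{Eq:Net}. As $n_1\tau\geq6C_1d$, we conclude that, for large enough $C_1$, the event
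\begin{equation}\label{Eq:Relative}
-A/2\preceq\hat\omega-\omega\preceq A/2
\end{equation}
has probability at least $1-\beta/4$.

Condition on a first stage for which~\eqref{Eq:Relative} holds. The upper inequality gives $\hat\omega-\tau I/2\preceq3\omega/2$, so $\tr(\hat\omega-\tau I/2)_+\leq3$. The lower inequality gives $\omega\preceq2\hat\omega+\tau I\preceq2\Omega+2\tau I$. Moreover, $I\preceq d\Omega$, and $\tau d\geq6$ because $s\leq d^2$. Hence
\begin{equation}\label{Eq:Omega}
\tr\Omega\leq4\qquad\text{and}\qquad\omega\preceq A\preceq4\tau d\,\Omega.
\end{equation}
The map $\mathcal{L}$ is self-adjoint and positive definite on $\mathcal{H}_d$. Its eigenvalues are at most $d$, and $\tr\{H\mathcal{L}^{-1}(H)\}=\tr(\Omega H^2)$. Let
\[
Q:=\tr\{\Delta\mathcal{L}(\Delta)\}=\tr\{\Omega\mathcal{L}(\Delta)^2\}.
\]
Writing $S$ for the matrix sign of $\Delta$, we have by Cauchy--Schwarz that
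\begin{equation}\label{Eq:Signal}
\epsilon^2\leq\{\tr(\Delta S)\}^2\leq Q\tr(\Omega S^2)\leq4Q.
\end{equation}

\emph{Second stage.} By Lemma~\ref{Lemma:Estimator} and~\eqref{Eq:Omega}, we have $\E\hat\Delta=\Delta$ and
\begin{equation}\label{Eq:Cov}
\Var\tr(H\hat\Delta)\leq\frac4{n_1}\tr(AH^2)\leq\frac{16\tau d}{n_1}\tr\{H\mathcal{L}^{-1}(H)\}\qquad\text{for all }H\in\mathcal{H}_d.
\end{equation}
Given the second stage, $Z_1$ has mean $\mu:=\tr(\Delta O)=\tr\{\mathcal{L}(\Delta)\hat\Delta\}$, and its variance is at most $q(\hat\Delta)$, where $q(X):=\tr\{\omega\mathcal{L}(X)^2\}$. From~\eqref{Eq:Cov},
\begin{equation}\label{Eq:Mean}
\E\mu=Q\qquad\text{and}\qquad\Var\mu\leq16\tau dQ/n_1.
\end{equation}
Let $(E_a)$ be an orthonormal basis of eigenvectors of $\mathcal{L}$, with eigenvalues $(l_a)$. The quadratic form $q$ is non-negative, and~\eqref{Eq:Cov} says that the covariance operator of $\hat\Delta$ is bounded above by $(16\tau d/n_1)\mathcal{L}^{-1}$. Therefore
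\begin{align}
\E q(\hat\Delta)&\leq q(\Delta)+\frac{16\tau d}{n_1}\sum_a\frac{q(E_a)}{l_a}=q(\Delta)+\frac{16\tau d}{n_1}\sum_al_a\tr(\omega E_a^2)\nonumber\\
&\leq4\tau dQ+\frac{32\tau d^3}{n_1}.\label{Eq:Noise}
\end{align}
In the last step we used~\eqref{Eq:Omega}, together with $l_a\leq d$, $\sum_aE_a^2=dI$ and $\tr\omega=2$.

\emph{Third stage.} Condition~\eqref{Eq:n1} and $s\leq d^2$ imply that
\[
\frac{\tau d}{n_1\epsilon^2}\leq\frac6{C_1}\qquad\text{and}\qquad\frac{\tau d^3}{n_1^2\epsilon^4}\leq\frac6{C_1^2}.
\]
By~\eqref{Eq:Signal},~\eqref{Eq:Mean} and Chebyshev's inequality, $\Pb(\mu<Q/2)\leq256\tau d/(n_1\epsilon^2)\leq\beta/8$ for large enough $C_1$. By Markov's inequality, $q(\hat\Delta)$ exceeds $8/\beta$ times the bound~\eqref{Eq:Noise} with probability at most $\beta/8$. Outside these two events,
\[
\frac{q(\hat\Delta)}{n_1\mu^2}\leq\frac{32}\beta\biggl(\frac{16\tau d}{n_1\epsilon^2}+\frac{512\tau d^3}{n_1^2\epsilon^4}\biggr).
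\]
Since also $n_1\geq C_1$, the hypothesis of Lemma~\ref{Lemma:Perm}(ii) then holds for large enough $C_1$. The Type II error is thus at most $\beta/4+\beta/8+\beta/8+\beta/2=\beta$.
\end{proof}

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of Lemma~\ref{Lemma:Fisher}]
Let $p_x:=\tr(\Lambda_x\rho^{\otimes s})$. For $p_x>0$, define the state
\[
\varrho_x:=p_x^{-1}(\rho^{1/2})^{\otimes s}\Lambda_x(\rho^{1/2})^{\otimes s},
\]
and let $K_x\in\mathcal{H}_d$ be the sum of its $s$ one-copy marginals. Then $\sum_xp_x\varrho_x=\rho^{\otimes s}$, so $\E K_X=s\rho$. The derivative of $\log p_x$ in a traceless direction $H$ is
\[
\tr(K_x\rho^{-1/2}H\rho^{-1/2})=\tr\{\rho^{-1/2}(K_x-s\rho)\rho^{-1/2}H\}.
\]
Thus $\Gamma_x$ is the traceless part of $\rho^{-1/2}(K_x-s\rho)\rho^{-1/2}$. It follows that $\E\Gamma_X=0$ and
\begin{equation}\label{Eq:Score}
\E\|\Gamma_X\|_\Fr^2\leq\|\rho^{-1}\|_\op^2\bigl\{\E\|K_X\|_\Fr^2-s^2\tr(\rho^2)\bigr\}.
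\end{equation}
A vector majorised by $\lambda$ has Euclidean norm at most $\|\lambda\|_2$. Hence, by \textbf{(S1)}, for every $H\in\mathcal{H}_d$,
\[
\tr(K_xH)=\tr\Bigl(\varrho_x\sum_iH^{(i)}\Bigr)\leq\|H\|_\Fr\sum_\lambda\|\lambda\|_2\tr(\varrho_x\Pi_\lambda).
\]
Take $H=K_x$, apply Jensen's inequality and average over $x$. This gives $\E\|K_X\|_\Fr^2\leq\E\|\lambda\|_2^2$, where $\lambda$ is distributed as in \textbf{(S3)}. Each transposition has mean $\tr(\rho^2)$ in the state $\rho^{\otimes s}$, so by \textbf{(S2)},
\[
\E\|\lambda\|_2^2=s(s-1)\tr(\rho^2)+\E\|\lambda'\|_2^2\leq s^2\tr(\rho^2)+s\,\E\ell(\lambda).
\]
The result follows from~\eqref{Eq:Score} and Lemma~\ref{Lemma:Height}.
\end{proof}

For the next proof we use the Bogoliubov--Kubo--Mori inner product. For $\Theta\succ0$ and Hermitian $X$ and $Y$ of the same size, it is defined by
\[
\langle X,Y\rangle_\Theta:=\int_0^\infty\tr\{X(\Theta+uI)^{-1}Y(\Theta+uI)^{-1}\}\,du,
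\]
and we write $\|\cdot\|_\Theta$ for the associated norm. The following properties are standard; see \citet{GR22} for comparisons of the type in (i).

\begin{lemma}\label{Lemma:BKM}
Let $\Theta\succ0$.
\begin{enumerate}
\item[(i)] If $\Theta+Z\succeq0$, then $D(\Theta+Z\|\Theta)-\tr Z\leq\|Z\|_\Theta^2$. If also $Z\preceq\Theta$, then $D(\Theta+Z\|\Theta)-\tr Z\geq\|Z\|_\Theta^2/4$.
\item[(ii)] If $\vartheta$ is a random state with mean $\Theta$, and $Y$ is a bounded real random variable, then $\|\E(Y\vartheta)\|_\Theta^2\leq\E(Y^2)$.
\item[(iii)] For Hermitian $Z_1,\ldots,Z_M$, we have $\|\sum_aZ_a\otimes F_a/d\|_{\Theta\otimes I/d}^2=\sum_a\|Z_a\|_\Theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A change of variable gives $\|Z\|_{k\Theta}^2=\|Z\|_\Theta^2/k$ for $k>0$. Also, $\|Z\|_\Theta$ is decreasing in $\Theta$, because inversion reverses the semidefinite order and $\tr(ZXZX)$ is increasing in $X\succeq0$. Taylor's theorem gives
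\[
D(\Theta+Z\|\Theta)-\tr Z=\int_0^1(1-u)\|Z\|_{\Theta+uZ}^2\,du.
\]
Part (i) follows because $\Theta+uZ\succeq(1-u)\Theta$, while $\Theta+uZ\preceq2\Theta$ if $Z\preceq\Theta$.

For (ii), note that $\langle X,X'\rangle_\Theta\geq0$ when $X,X'\succeq0$, and that $\langle X,\Theta\rangle_\Theta=\tr X$. If $(Y',\vartheta')$ is an independent copy of $(Y,\vartheta)$, then, using $YY'\leq(Y^2+Y'^2)/2$,
\[
\|\E(Y\vartheta)\|_\Theta^2=\E\{YY'\langle\vartheta,\vartheta'\rangle_\Theta\}\leq\E\{Y^2\langle\vartheta,\Theta\rangle_\Theta\}=\E(Y^2).
\]
Part (iii) follows from the scaling relation above and the identity
\[
\langle Z_a\otimes F_a,Z_b\otimes F_b\rangle_{\Theta\otimes I}=\langle Z_a,Z_b\rangle_\Theta\tr(F_aF_b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lemma:NextBatch}]
Write $\E_X$ for conditional expectation given $X$. Let $\varrho_j:=\E_X(\rho_\xi^{\otimes j})\succ0$, with $\varrho_0:=1$. Since $\varrho_{j-1}$ is a marginal of $\varrho_j$,
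\[
D(\varrho_j\|\varrho_{j-1}\otimes I/d)=\log d+\tr(\varrho_j\log\varrho_j)-\tr(\varrho_{j-1}\log\varrho_{j-1}),
\]
and therefore
\begin{equation}\label{Eq:Telescope}
D\bigl(\varrho_s\|(I/d)^{\otimes s}\bigr)=\sum_{j=1}^sD(\varrho_j\|\varrho_{j-1}\otimes I/d).
\end{equation}
Fix $j\in[s]$, and put $\vartheta:=\rho_\xi^{\otimes(j-1)}$, $\Theta:=\varrho_{j-1}$ and $Z_a:=\E_X(\xi_a\vartheta)$. Expand $V=\sum_aV_aF_a$ and $U=\sum_aU_aF_a$, so that $U_a=\xi_a/(\kappa M^{1/2})$. Then
\[
\varrho_j-\Theta\otimes I/d=\eta\sum_a\E_X(V_a\vartheta)\otimes F_a/d,
\]
and this operator has trace zero. By parts (i), (iii) and (ii) of Lemma~\ref{Lemma:BKM}, in that order,
\begin{equation}\label{Eq:OneCopy}
D(\varrho_j\|\Theta\otimes I/d)\leq\eta^2\sum_a\|\E_X(V_a\vartheta)\|_\Theta^2\leq\frac{2\eta^2}{M}\sum_a\|Z_a\|_\Theta^2+2\eta^2\,\E_X\sum_a(V_a-U_a)^2.
\end{equation}
The convex set that defines $V$ contains the origin, so
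\[
\sum_a(V_a-U_a)^2=\|V-U\|_\Fr^2/d\leq\|U\|_\Fr^2/d\leq1.
\]
The final term in~\eqref{Eq:OneCopy} therefore has expectation at most $2\eta^2\,\Pb(V\neq U)$.

To control the remaining sum, introduce signs $\zeta_1,\ldots,\zeta_M$ that are conditionally independent given $(\xi,X)$, with $\E(\zeta_a\mid\xi,X)=\xi_a$. Unconditionally, they are independent and uniform. Let $\mathsf{R}$ be a quantum register whose state, given $(\xi,X,\zeta)$, is $\vartheta$. Given $X$, the joint state of $(\zeta_a,\mathsf{R})$ is block diagonal, with blocks $(\Theta\pm Z_a)/2$. Since $-\Theta\preceq Z_a\preceq\Theta$, Lemma~\ref{Lemma:BKM}(i) gives
\[
\MI(\zeta_a;X,\mathsf{R})=\frac12\E\bigl\{D(\Theta+Z_a\|\Theta)+D(\Theta-Z_a\|\Theta)\bigr\}\geq\frac14\E\|Z_a\|_\Theta^2.
\]
By data processing, the independence of the signs and the chain rule,
\[
\sum_a\MI(\zeta_a;X,\mathsf{R})\leq\sum_a\MI(\zeta_a;X,\mathsf{R},\zeta_1,\ldots,\zeta_{a-1})=\MI(\zeta;X,\mathsf{R})=\MI(\zeta;X)+\MI(\zeta;\mathsf{R}\mid X).
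\]
Here $\MI(\zeta;X)\leq\MI(\xi;X)$. Writing $\Theta_0:=(I/d)^{\otimes(j-1)}$, we also have
\begin{align*}
\MI(\zeta;\mathsf{R}\mid X)&=\E D\bigl(\E(\vartheta\mid\zeta,X)\,\|\,\Theta_0\bigr)-\E D(\Theta\|\Theta_0)\\
&\leq\E D(\vartheta\|\Theta_0)=(j-1)\,\E D(\rho_\xi\|I/d)\leq s\eta^2,
\end{align*}
by convexity and the bound $D(\rho_\xi\|I/d)\leq\eta^2\tr(V^2)/d\leq\eta^2$ from Lemma~\ref{Lemma:BKM}(i). Hence
\[
\sum_a\E\|Z_a\|_\Theta^2\leq4\{\MI(\xi;X)+s\eta^2\}.
\]
Substituting this into~\eqref{Eq:OneCopy} and summing over $j$ in~\eqref{Eq:Telescope} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:KL}]
We may condition on the seed, which has the same distribution under $\Pb_0$ and $\Pb_1$ and is independent of $\xi$. Let $X=(X_1,\ldots,X_m)$ be the outcomes, and let $p_\rho(x)$ be their density when the state is $\rho$. The gradient of $\log p_\rho(X)$ in traceless directions is a sum of one score from each round, and by Lemma~\ref{Lemma:Fisher} these scores are martingale differences. Since $\|\rho_\xi^{-1}\|_\op\leq2d$, the gradient at $\rho=\rho_\xi$ has mean squared Frobenius norm at most $4d^2N\min(d,6s^{1/2})$.

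Projection onto a convex set is $1$-Lipschitz. The map $\xi\mapsto\rho_\xi$ is therefore Lipschitz from Euclidean to Frobenius norm, with constant at most $\eta/(dM)^{1/2}$, and its increments are traceless. By the chain rule, for almost every $\xi$,
\begin{equation}\label{Eq:FisherXi}
\sum_x\frac{\|\nabla_\xi\,p_{\rho_\xi}(x)\|_2^2}{p_{\rho_\xi}(x)}\leq\frac{\eta^2}{dM}\cdot4d^2N\min(d,6s^{1/2})\leq48N\eta^2\min\biggl(1,\frac{s^{1/2}}d\biggr).
\end{equation}

We pass from Fisher information to mutual information by a logarithmic Sobolev inequality, as in \citet{ALPC19}. The inequality of \citet{Gross75} states that, under a standard Gaussian distribution, every Lipschitz function $f$ satisfies
\[
\mathrm{Ent}(f^2):=\E(f^2\log f^2)-\E(f^2)\log\E(f^2)\leq2\,\E\|\nabla f\|_2^2.
\]
The uniform distribution on $[-1,1]$ is the image of the standard Gaussian under $2\Phi-1$, where $\Phi$ is the standard normal distribution function, and this map is $(2/\pi)^{1/2}$-Lipschitz. The same inequality therefore holds for $\xi$ with constant $4/\pi$. We apply it to $f(\xi)=p_{\rho_\xi}(x)^{1/2}$, which is either identically zero or positive and Lipschitz, because $\rho_\xi\succeq I/(2d)$. Summing over $x$ and using~\eqref{Eq:FisherXi},
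\begin{equation}\label{Eq:Info}
\MI(\xi;X)=\sum_x\mathrm{Ent}\bigl(p_{\rho_\xi}(x)\bigr)\leq\frac{48}{\pi}N\eta^2\min\biggl(1,\frac{s^{1/2}}d\biggr)\leq16N\eta^2\min\biggl(1,\frac{s^{1/2}}d\biggr).
\end{equation}

Now let $X_{<b}:=(X_1,\ldots,X_{b-1})$. Given $X_{<b}$, the outcome $X_b$ arises from one and the same measurement under both distributions. This measurement is applied to $\E(\rho_\xi^{\otimes s}\mid X_{<b})$ under $\Pb_1$, and to $(I/d)^{\otimes s}$ under $\Pb_0$. By the chain rule, data processing and Lemma~\ref{Lemma:NextBatch},
\begin{align*}
D(\Pb_1\|\Pb_0)&\leq\sum_{b=1}^m\E D\bigl(\E(\rho_\xi^{\otimes s}\mid X_{<b})\,\big\|\,(I/d)^{\otimes s}\bigr)\\
&\leq\frac{8N\eta^2}M\bigl\{\MI(\xi;X)+s\eta^2\bigr\}+2N\eta^2\,\Pb(V\neq U).
\end{align*}
The result follows from~\eqref{Eq:Info} and $M\geq d^2/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Main}}

\begin{proof}[Proof of the upper bound]
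Consider problem (T) with $\epsilon\leq1$. There are three cases.
\begin{itemize}
\item If $t\leq3$, then Theorem~\ref{Thm:Across} with $s=1$ gives $n^*\lesssim d^{3/2}/\epsilon^2\lesssim R(d,t,\epsilon)$.
\item If $t\geq4$ and $t^{3/4}\geq d^{1/2}/\epsilon^2$, then the minimum in the definition of $R$ is $d^2/(t\epsilon^4)$, and Proposition~\ref{Prop:Within} gives the claim.
\item If $t\geq4$ and $t^{3/4}<d^{1/2}/\epsilon^2$, take $s:=\min(t,d^2)$ in Theorem~\ref{Thm:Across}. Then
\[
s\leq ds^{1/2}\leq\frac{d^{3/2}}{s^{1/4}\epsilon^2}=R(d,t,\epsilon),
\]
so~\eqref{Eq:n1} is satisfied by a multiple $n_1$ of $s$ with $n_1\lesssim R(d,t,\epsilon)$.
\end{itemize}
Problems (M) and (C) follow by preparing copies of $\sigma$ as part of each measurement. For (I), run the two-sample test with batch size $\lfloor t/2\rfloor$, building each copy of $\rho_1\otimes\rho_2$ from two copies of $\rho$. This at most doubles both the batch size and the sample size, and $R(d,\lfloor t/2\rfloor,\epsilon)\leq3R(d,t,\epsilon)$ for $t\geq2$.
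\end{proof}

\begin{proof}[Proof of the lower bound]
A test for (C) or (T) yields a test for (M), so it suffices to treat (M) and (I). For (M), let $\mathcal{V}$ consist of all traceless Hermitian matrices, so that $M=d^2-1$. For (I), let $\mathcal{V}$ be spanned by the products $X_1\otimes X_2$ of traceless Hermitian matrices, so that $M=(d_1^2-1)(d_2^2-1)$. In both cases $M\geq d^2/2$, and $I/d$ satisfies $H_0$. In (I), both marginals of $\rho_\xi$ are maximally mixed. Hence, in both cases, $\rho_\xi$ satisfies $H_1$ whenever $\|\rho_\xi-I/d\|_1\geq\epsilon$.

\emph{Separation.} Let $\gamma:=1-\alpha-\beta$. For a unit vector $w$, Bessel's inequality gives $\sum_a(w^*F_aw)^2\leq d$. By Hoeffding's inequality and~\eqref{Eq:Net},
\[
\Pb(V\neq U)=\Pb(\|U\|_\op>1)\leq2\cdot81^d\exp\Bigl(-\frac{\kappa^2M}{8d}\Bigr)\leq2\cdot81^de^{-\kappa^2d/16}.
\]
Choose $\kappa=\kappa(\gamma)\geq1$ so that the right-hand side is at most $\gamma e^{-d}/4$ for all $d\geq2$. Next, put $\delta:=\gamma^2/128$. If $\sum_a\xi_a^2<\delta M$, then more than half of the $\xi_a$ satisfy $\xi_a^2<2\delta$. By Markov's inequality, this has probability at most $2(2\delta)^{1/2}=\gamma/4$. So, with probability at least $1-\gamma/2$,
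\[
\|\rho_\xi-I/d\|_1=\frac{\eta\|V\|_1}d\geq\frac{\eta\|V\|_\Fr^2}d=\frac{\eta}{\kappa^2M}\sum_a\xi_a^2\geq\frac{\eta\delta}{\kappa^2}.
\]
We take $\epsilon_0:=\delta/(2\kappa^2)$ and $\eta:=\kappa^2\epsilon/\delta\leq1/2$, so that the right-hand side equals $\epsilon$.

\emph{Reduction to equal batches.} Consider an $(n,t)$-test with the required error probabilities, and note that $n\geq1$ because $\alpha+\beta<1$. Put $t':=\min(t,n)$ and $s:=2t'$. Take $s$ fresh copies, and carry out successive rounds of the test on them until at least $t'$ of them have been used or the test has stopped. Then discard the remainder and repeat. Each repetition is a single measurement on $s$ copies, and $m:=\lceil n/t'\rceil$ repetitions suffice. The test is therefore a function of a procedure of the form in Theorem~\ref{Thm:KL}, with $N=ms\leq4n$.

\emph{Conclusion.} The test rejects with probability at most $\alpha$ under $\Pb_0$, and with probability at least $1-\beta-\gamma/2$ under $\Pb_1$. The total variation distance between these distributions is thus at least $\gamma/2$, and Pinsker's inequality gives $D(\Pb_1\|\Pb_0)\geq\gamma^2/2$. It follows that one of the three terms in Theorem~\ref{Thm:KL} is at least $\gamma^2/6$. Since $\eta\asymp\epsilon$ and $s\leq2\min(t,n)$, the three possibilities imply, respectively, that
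\[
n\gtrsim\max\biggl(\frac d{\epsilon^2},\frac{d^{3/2}}{t^{1/4}\epsilon^2}\biggr),\qquad n\gtrsim\max\biggl(\frac d{\epsilon^2},\frac{d^2}{t\epsilon^4}\biggr),\qquad n\gtrsim\frac{e^d}{\epsilon^2}\geq\frac{d^{3/2}}{\epsilon^2}.
\]
Each of the three right-hand sides is at least $R(d,t,\epsilon)$, which completes the proof.
\end{proof}

\end{document}
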